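\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}

\title{Automorphisms of blown-up planes over finite fields}
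\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The blowup of the projective plane at $n\geq 10$ generic points has no nontrivial automorphism. We show that over finite fields the opposite behavior is typical. For a proportion of the $n$-tuples in $\PP^2(\FF_q)$ that tends to $1$ with $q$, the blowup has an automorphism of positive entropy, and its automorphism group has the largest possible Zariski closure, up to finite index.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the blowup of $\PP^2$ at $n$ distinct rational points over a field $k$. Write $\Aut(X)^*$ for the group of isometries of $\Pic(X)$ induced by $k$-automorphisms of $X$. This group fixes the canonical class $K$ and acts on the lattice $\Lambda_n=K^\perp$, which has signature $(1,n-1)$ when $n\geq 10$. An automorphism has positive entropy if it has an eigenvalue of absolute value greater than $1$ on $\Pic(X)$. Hirschowitz \cite{Hirschowitz} and Koitabashi \cite{Koitabashi} proved that $X$ has no nontrivial automorphism if $n\geq 9$ and the points are generic. Genericity here means avoiding countably many subvarieties, so their theorem says nothing about finite fields. We ask whether it nevertheless describes most configurations over $\FF_q$. The answer is negative in a strong sense.

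\begin{theorem}\label{thm-main}
Fix $n\geq 10$. Among the $n$-tuples of distinct points in $\PP^2(\FF_q)$, consider those whose blowup $X$ has the following two properties.
\begin{enumerate}
\item The surface $X$ has an $\FF_q$-automorphism of positive entropy.
\item The Zariski closure of $\Aut(X)^*$ contains $\SO(\Lambda_n\otimes\RR)$.
\end{enumerate}
The proportion of such tuples tends to $1$ as $q$ tends to infinity through all prime powers.
\end{theorem}

The bound on $n$ is sharp, since positive entropy does not occur for $n\leq 9$. The theorem also has a consequence for the curves on $X$.

\begin{corollary}\label{cor-main}
Fix $n\geq 10$. For a proportion of the $n$-tuples in $\PP^2(\FF_q)$ that tends to $1$ with $q$, the group $\Aut(X)$ contains a nonabelian free group, and $X$ contains infinitely many smooth rational curves of self-intersection at most $-2$.
\end{corollary}

Earlier constructions of rational surfaces with many automorphisms use points in special position. Coble \cite{Coble} blew up the ten nodes of a rational sextic. McMullen \cite{McMullen} and Uehara \cite{Uehara} obtained positive entropy from points on a cuspidal cubic, and Bedford and Kim \cite{BK} from birational maps with special orbits. Cantat and Dolgachev \cite{CD} classified the surfaces for which $\Aut(X)^*$ has finite index in the Weyl group. For $n\geq 10$ these lie in a proper closed subset of the configuration space. Over $\overline{\FF}_p$ one can get a Zariski dense set of examples with positive entropy by applying Hrushovski's theorem \cite{Hrushovski} to the Cremona action, in the way that Fakhruddin \cite{Fakhruddin} produces periodic points. That argument gives no positive proportion, and it gives only a cyclic group on each surface.

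Our automorphisms come from nine-point surfaces. Suppose that $X$ maps onto a blowup $Y$ of nine points on a smooth cubic, and that $Y$ has no $(-2)$-curve. Over a finite field, $Y$ then has a group $\ZZ^8$ of automorphisms. The set $Y(\FF_q)$ is finite, so a subgroup of finite index lifts to $X$. Two different surfaces $Y$ are enough to prove the theorem for $n=10$. Each $Y$ has the required property with probability bounded below, and a ten-point surface has many such contractions. The main step is to prove that the resulting events are pairwise independent as $q\to\infty$.

Several of these ingredients are known. Harbourne \cite{Harbourne} lifted translations of rational elliptic surfaces to blowups at periodic points, and Oguiso \cite{Oguiso} used the finiteness of orbits over $\overline{\FF}_p$ for blowups of K3 surfaces. Nine-point surfaces without $(-2)$-curves over finite fields appear in Totaro's work on Hilbert's fourteenth problem \cite{Totaro}. Excluding $(-2)$-curves by applying Chebotarev's theorem to division points is a method of Castravet, Laface, Tevelev and Ugaglia \cite{CLTU}, which goes back to Lang and Trotter \cite{LT}.

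Theorem~\ref{thm-main} falls short of one natural stronger statement. We do not know whether its conclusion holds at every $\overline{\FF}_p$-point of some nonempty Zariski open set of configurations.

In Section~\ref{sec-2} we construct automorphisms from the Cremona action and give a criterion for the absence of $(-2)$-curves. Section~\ref{sec-3} expresses this criterion in terms of a Frobenius element and computes the relevant monodromy groups. We prove Theorem~\ref{thm-main} and Corollary~\ref{cor-main} in Section~\ref{sec-4}, leaving two facts of linear algebra to Section~\ref{sec-5}.

All parameter spaces below are schemes over $\ZZ$ or $\ZZ[1/\ell]$. We call an open subset \emph{large} if it is dense in every fiber. By the Lang--Weil bound, a large open subset of such a space contains a proportion $1-O(1/q)$ of its $\FF_q$-points.

\section{The Cremona action}\label{sec-2}

\subsection{Changing the contraction.}

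We recall the action of the Weyl group on configurations of points \cite{Nagata,DO}. Let $n\geq 9$. Let $N_n\subseteq(\PP^2)^{n-4}$ be the space of tuples $P=(p_1,\ldots,p_n)$ with no three points collinear, where $p_1,p_2,p_3$ are the coordinate points and $p_4=(1:1:1)$. The space of all $n$-tuples with no three points collinear is $N_n\times\PGL_3$. Hence we may compute proportions in $N_n(\FF_q)$.

The Picard group of the blowup $X_P$ has the usual basis $H,E_1,\ldots,E_n$. The Weyl group $W_n$ is generated by the reflections $s_i(x)=x+(x\cdot\alpha_i)\alpha_i$ in the classes
\[ \alpha_0=H-E_1-E_2-E_3,\qquad \alpha_i=E_i-E_{i+1}\quad(1\leq i<n).\]
For $i>0$, let $\sigma_i$ be the involution of $N_n$ that exchanges $p_i$ with $p_{i+1}$ and then renormalizes the first four points. Let $\sigma_0$ apply the map $(x:y:z)\mapsto(1/x:1/y:1/z)$ to $p_5,\ldots,p_n$. The tuple $\sigma_0(P)$ consists of distinct points, but three of them may be collinear. Thus $\sigma_0$ is an involution of a large open subset of $N_n$. For every $i$ and every $P\in N_n$ there is an isomorphism $X_P\to X_{\sigma_i(P)}$ whose pullback on Picard groups is $s_i$.

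Now write $w\in W_n$ as a word in the $s_i$ and compose the corresponding maps. On the large open subset where all intermediate tuples lie in $N_n$, we get an open immersion $P\mapsto P^w$ into $N_n$ and isomorphisms
\[ \phi_w\colon X_P\to X_{P^w},\qquad \phi_w^*=w.\]
Both $P^w$ and $\phi_w$ are defined over the same field as $P$.

\begin{definition}
The surface $X_P$ is \emph{unnodal} if, over the algebraic closure, it contains no smooth rational curve of self-intersection at most $-2$.
\end{definition}

\begin{lemma}\label{lem-finite}
Let $P\in N_n(\FF_q)$. If $X_P$ is unnodal, then $\Aut(X_P)^*$ contains a subgroup of finite index in $W_n$.
\end{lemma}

\begin{proof}
If some intermediate tuple had three collinear points, the line through them would give a smooth rational curve on $X_P$ of self-intersection at most $-2$. Hence $P^w$ is defined for every $w\in W_n$, and it lies in the finite set $N_n(\FF_q)$. When $P^w=P^{w'}$, the automorphism $\phi_w^{-1}\circ\phi_{w'}$ acts on $\Pic(X_P)$ by $w'w^{-1}$. The index is therefore at most $|N_n(\FF_q)|$.
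\end{proof}

\begin{lemma}\label{lem-lift}
Let $X\to Y$ be the blowup of a smooth projective surface over $\FF_q$ at distinct $\FF_q$-points. Then a subgroup of finite index in $\Aut(Y)$ lifts to $X$ and preserves each exceptional curve.
\end{lemma}

\begin{proof}
Take the kernel of the action on the finite set $Y(\FF_q)$.
\end{proof}

\subsection{Nine points.}

Let $N\subseteq N_9$ be the large open subset where the nine points lie on a unique cubic and this cubic is smooth. For $P\in N$, let $B\subseteq X_P$ be the strict transform of the cubic and let $J=\Pic^0(B)$. The class of $B$ is $-K$, so restriction to $B$ defines a homomorphism
\[ \chi\colon\Lambda_9\to J,\qquad \chi\Big(dH-\sum m_iE_i\Big)=\cO_B(d)\Big(-\sum m_ip_i\Big).\]

The lattice $\Lambda_9$ is the orthogonal sum of its radical $\ZZ K$ and a negative definite root lattice of type $E_8$ with simple roots $\alpha_0,\ldots,\alpha_7$. Fix $\ell\in\{31,37\}$ and define
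\[ \lambda\colon\Lambda_9\to\FF_\ell,\qquad \lambda(K)=0,\quad \lambda(\alpha_0)=\cdots=\lambda(\alpha_7)=1.\]
A class in $\Lambda_9$ of square $-2$ is the sum of a multiple of $K$ and a root of this root lattice. The height of such a root is nonzero and has absolute value at most $29$. Hence $\lambda$ vanishes on no class of square $-2$.

\begin{lemma}\label{lem-unnodal}
Let $P\in N(\FF_q)$. Assume that $\lambda=\theta\circ\chi$ for some homomorphism $\theta\colon J(\FF_q)\to\FF_\ell$. Then $X_P$ is unnodal.
\end{lemma}

\begin{proof}
Let $R$ be a smooth rational curve with $R^2\leq-2$. By adjunction, $0\leq B\cdot R=R^2+2$. Thus $R^2=-2$ and $R$ is disjoint from $B$. This gives $\chi(R)=0$ and hence $\lambda(R)=0$, which is impossible.
\end{proof}

\section{The monodromy of division points}\label{sec-3}

In this section we work over $\ZZ[1/\ell]$, and $k$ is an algebraically closed field of characteristic different from $\ell$.

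\subsection{One contraction.}

Let $\widetilde N\to N$ be the finite \'etale cover whose fiber over $P$ consists of the pairs
\[ \psi\colon\FF_\ell^2\xrightarrow{\ \sim\ }J[\ell],\qquad \tilde\chi\in\Hom(\Lambda_9,J)\ \text{ with }\ \ell\tilde\chi=\chi.\]
It is a torsor under the first of the two groups
\[ G=\Hom(\Lambda_9,\FF_\ell^2)\rtimes\GL_2(\FF_\ell),\qquad G^\circ=\Hom(\Lambda_9,\FF_\ell^2)\rtimes\SL_2(\FF_\ell).\]
For $P\in N(\FF_q)$, the Frobenius map $F$ determines an element $(c,A)\in G$, up to conjugation, by
\[ F\circ\psi=\psi\circ A,\qquad F\circ\tilde\chi=\tilde\chi+\psi\circ c.\]
By the Weil pairing, $(c,A)$ lies in the coset $G_q$ of $G^\circ$ defined by $\det A=q$.

Let $\cA\subseteq G$ be the set of $(c,A)$ for which there is a linear form $\mu$ on $\FF_\ell^2$ with
\[ \mu\circ A=\mu,\qquad \mu\circ c=\lambda.\]
Conjugation by $(b,h)$ takes $(c,A)$ to $(hc+(1-hAh^{-1})b,\ hAh^{-1})$. Replacing $\mu$ with $\mu h^{-1}$ shows that $\cA$ is invariant under conjugation. The set $\cA$ meets every coset $G_q$: take $A=\operatorname{diag}(1,q)$, $c=(\lambda,0)$, and $\mu$ the first coordinate.

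\begin{lemma}\label{lem-frob}
If the Frobenius element of $P\in N(\FF_q)$ lies in $\cA$, then $X_P$ is unnodal.
\end{lemma}

\begin{proof}
For $a\in J(\FF_q)$, choose $\tilde a$ with $\ell\tilde a=a$ and set $\theta(a)=\mu\psi^{-1}(F\tilde a-\tilde a)$. Adding $\psi(u)$ to $\tilde a$ changes this value by $\mu(A-1)u=0$. Hence $\theta$ is a well defined homomorphism, and $\theta\circ\chi=\mu\circ c=\lambda$. Now apply Lemma~\ref{lem-unnodal}.
\end{proof}

We use two results of Igusa \cite{Igusa3,IgusaK}. First, for an elliptic curve over $k(j)$ with invariant $j$, the Galois group acts on the $\ell$-torsion through all of $\SL_2(\FF_\ell)$. Second, the modular curve $X_0(\ell)$ has good reduction away from $\ell$. For both of our values of $\ell$ this curve has genus $2$.

\begin{lemma}\label{lem-mono}
The monodromy group of $\widetilde N_k\to N_k$ is $G^\circ$.
\end{lemma}

\begin{proof}
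The monodromy group lies in $G^\circ$ by the Weil pairing. Let $\cB$ be the variety of smooth plane cubics with nine marked points, not necessarily distinct. It is smooth and irreducible, and it contains $N_k\times\PGL_3$ as a dense open subset. The formula for $\chi$ extends the cover to $\cB$, so we may compute the monodromy there.

The variety $\cB$ contains a Weierstrass family with invariant $j$ over an open subset of the $j$-line, with all nine points at the origin. By Igusa's theorem, the monodromy group surjects onto $\SL_2(\FF_\ell)$.

Now fix the cubic $B$ and vary the points. After choosing an origin on $B$, the map $B^9\to\Hom(\Lambda_9,J)$ that sends the points to $\chi$ is a translate of a homomorphism. Up to sign, this homomorphism is induced by
\[ \Lambda_9\to\ZZ^9,\qquad dH-\sum m_iE_i\mapsto(m_1,\ldots,m_9),\]
which is injective with cokernel $\ZZ/3\ZZ$. It is therefore an isogeny of degree prime to $\ell$. The pullback of multiplication by $\ell$ along such an isogeny is connected. Hence the monodromy group contains $\Hom(\Lambda_9,\FF_\ell^2)$.
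\end{proof}

\begin{lemma}\label{lem-normal}
Every proper normal subgroup of $G^\circ$ lies in the kernel of $G^\circ\to\PSL_2(\FF_\ell)$.
\end{lemma}

\begin{proof}
The proper normal subgroups of $\SL_2(\FF_\ell)$ are central. Hence a normal subgroup that is not in this kernel surjects onto $\SL_2(\FF_\ell)$. In particular it contains an element $(c,-1)$. The commutator of $(b,1)$ with this element is $(2b,1)$, so the subgroup is all of $G^\circ$.
\end{proof}

\subsection{Two contractions.}\label{sec-two}

We view $W_9$ as the subgroup of $W_{10}$ generated by $s_0,\ldots,s_8$. The orbit $W_9E_9$ is infinite, as one sees from formula (\ref{eq-trans}) below. Fix an integer $r\geq 2$ and choose $w_1,\ldots,w_r\in W_9$ such that the classes $e_i=w_iE_9$ are distinct. The element $w_is_9\in W_{10}$ takes the standard basis to
\[ w_iH,\ w_iE_1,\ \ldots,\ w_iE_8,\ E_{10},\ e_i.\]
For $P\in N_{10}$, let $\pi_i(P)$ consist of the first nine points of $P^{w_is_9}$. Thus $X_{\pi_i(P)}$ is obtained from $X_P$ by contracting a $(-1)$-curve of class $e_i$. There is a large open subset $U\subseteq N_{10}$ on which all $\pi_i$ are defined and take values in $N$.

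\begin{theorem}\label{thm-indep}
For $i\neq j$, the monodromy group of the cover $\pi_i^*\widetilde N\times_U\pi_j^*\widetilde N$ over $U_k$ is $G^\circ\times G^\circ$.
\end{theorem}

\begin{proof}
The map $\pi_i$ is an open immersion into $N\times\PP^2$ followed by the projection. By Lemma~\ref{lem-mono}, the monodromy group surjects onto each factor $G^\circ$. Let
\[ \rho_i,\rho_j\colon\pi_1^{\text{\'et}}(U_k)\to\PSL_2(\FF_\ell)\]
be the induced homomorphisms. If the monodromy group is not the full product, then Goursat's lemma and Lemma~\ref{lem-normal} show that $\rho_i$ and $\rho_j$ have the same kernel. We rule this out by finding a curve along which only $\rho_i$ ramifies.

Let $\Omega$ be an algebraic closure of the function field of $N_k$, let $Q\in N(\Omega)$ be the generic configuration, and let $Y=X_Q$. The fiber of $U$ over $Q$ parametrizes the tenth point. We regard it as a dense open subset $V\subseteq Y$ and restrict $\rho_i,\rho_j$ to $V$.

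The configuration $Q^{w_i}$ is again generic. Hence contracting $e_i$ on $Y$ gives a del Pezzo surface of degree one. Every member of its anticanonical pencil is integral, because it has degree one with respect to an ample divisor. Let $t_i\colon Y\dashrightarrow\PP^1$ be this pencil, and let $\Sigma_i\subseteq\PP^1$ be the set of singular members. The only member through the image of $e_i$ is the cubic through $Q^{w_i}$, which is smooth. It follows that every singular member gives an integral curve on $Y$ of class $-K_Y+e_i$.

For $y\in V$, the cubic through $\pi_i(Q,y)$ is the member $t_i(y)$ of the pencil. Therefore $\rho_i|_V$ is pulled back from the projective $\ell$-torsion representation of the pencil over $\PP^1\smallsetminus\Sigma_i$.

We claim that this representation is nontrivial. The pencil of cubics through eight generic points has nonconstant $j$-invariant. Indeed, this is an open condition, and it holds for eight of the nine points in which two smooth cubics with different invariants meet transversely. If the representation were trivial, the Jacobian of the generic member would have a rational subgroup of order $\ell$. This would give a nonconstant map $\PP^1\to X_0(\ell)$, contrary to L\"uroth's theorem.

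Since $\PP^1$ is simply connected, the representation ramifies at some point of $\Sigma_i$. Let $D\subseteq Y$ be the corresponding member. It is reduced, so $t_i$ is smooth at its generic point, and $\rho_i$ ramifies along $D$. On the other hand, $\rho_j$ can ramify only along singular members of $t_j$. These are integral curves of class $-K_Y+e_j$, and so none of them is $D$. Hence the two kernels are different.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}.}\label{sec-4}

We use Chebotarev's theorem in the following uniform form; see \cite[Section~9.7]{KS}. Let $U$ be smooth and of finite type over $\ZZ[1/\ell]$, with geometrically irreducible fibers. Consider a torsor over $U$ under a finite group $\Gamma$. Assume that its monodromy group on every geometric fiber is the same normal subgroup $\Gamma^\circ$, and that $\Gamma/\Gamma^\circ$ is abelian. Then the Frobenius elements of the points of $U(\FF_q)$ lie in a single coset $\Gamma_q$ of $\Gamma^\circ$. The proportion of them that lie in a conjugation invariant set $S\subseteq\Gamma$ is
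\[ \frac{|S\cap\Gamma_q|}{|\Gamma^\circ|}+O(q^{-1/2}).\]
The error term comes from Deligne's bounds \cite{Deligne}. Its constant does not depend on the characteristic, because the compactly supported $\ell$-adic Betti numbers of the fibers of the torsor are bounded.

\begin{proposition}\label{prop-two}
For a proportion of $P\in N_{10}(\FF_q)$ that tends to $1$ with $q$, there are distinct classes $e,e'\in W_9E_9$ represented by $(-1)$-curves on $X_P$, each of which contracts to an unnodal surface $X_Q$ with $Q\in N(\FF_q)$.
\end{proposition}

\begin{proof}
Every $q$ is prime to $31$ or to $37$, so we may fix $\ell$ and let $q$ be prime to it. Fix $r\geq 2|G^\circ|$, and let $U$ and $\pi_1,\ldots,\pi_r$ be as in Section~\ref{sec-two}. For $P\in U(\FF_q)$, let $Z(P)$ be the number of indices $i$ such that the Frobenius element of $\pi_i(P)$ lies in $\cA$. By Lemma~\ref{lem-frob}, the conclusion holds whenever $Z(P)\geq2$.

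Set $c_q=|\cA\cap G_q|/|G^\circ|$. Then $c_q\geq 1/|G^\circ|$, so $rc_q\geq 2$. By Theorem~\ref{thm-indep} and Chebotarev's theorem, a given index is counted with probability $c_q+o(1)$, and two given indices are both counted with probability $c_q^2+o(1)$. Hence the mean of $(Z-rc_q)^2$ is $rc_q(1-c_q)+o(1)$. If $Z\leq1$, then $|Z-rc_q|\geq rc_q/2$. The proportion of such $P$ is therefore at most
\[ \frac{4}{rc_q}+o(1)\leq\frac{4|G^\circ|}{r}+o(1).\]
Since $U$ is large, the proportion of $P\in N_{10}(\FF_q)$ for which the conclusion fails has upper limit at most $4|G^\circ|/r$. This holds for all large $r$.
\end{proof}

It remains to describe the group that two such contractions produce. Let $f\in\Lambda_{10}$ be a nonzero isotropic vector and let $v\in\Lambda_{10}\cap f^\perp$. Define
\begin{equation}\label{eq-trans}
 t_{f,v}(x)=x+(x\cdot f)\,v-\Big(x\cdot v+\frac{v^2}{2}\,(x\cdot f)\Big)f.
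\end{equation}
The map $v\mapsto t_{f,v}$ is a homomorphism into the isometry group of the Picard lattice. We denote its image by $T_f$. For $f=-K+E_{10}$, the group $T_f$ is the translation subgroup of the affine Weyl group $W_9$.

\begin{lemma}\label{lem-ten}
Let $f,f'\in\Lambda_{10}$ be nonproportional isotropic vectors. Let $\Gamma$ be a group of isometries of $\Lambda_{10}$ that contains subgroups of finite index in $T_f$ and in $T_{f'}$. Then some element of $\Gamma$ has an eigenvalue of absolute value greater than $1$, and the Zariski closure of $\Gamma$ contains $\SO(\Lambda_{10}\otimes\RR)$.
\end{lemma}

For $10\leq j\leq n$, let $V_j\subseteq\Lambda_n\otimes\RR$ be the subspace of classes in the span of $H,E_1,\ldots,E_9,E_j$. It is a copy of $\Lambda_{10}\otimes\RR$. We let $\SO(V_j)$ act trivially on the orthogonal complement of $V_j$.

\begin{lemma}\label{lem-n}
An algebraic subgroup of the orthogonal group of $\Lambda_n\otimes\RR$ that contains every $\SO(V_j)$ contains $\SO(\Lambda_n\otimes\RR)$.
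\end{lemma}

Both lemmas are proved in the next section.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
First let $n=10$, and take $P,e,e'$ as constructed in Proposition~\ref{prop-two}. The anticanonical classes of the two nine-point surfaces pull back to $f=-K+e$ and $f'=-K+e'$. These classes are distinct and both have degree $1$ on $E_{10}$, so they are not proportional. By Lemmas~\ref{lem-finite} and~\ref{lem-lift}, the group $\Aut(X_P)^*$ contains subgroups of finite index in $T_f$ and $T_{f'}$. Lemma~\ref{lem-ten} gives (1) and (2).

Now let $n>10$. For a proportion of $P$ tending to $1$, each of the configurations $(p_1,\ldots,p_9,p_j)$, $10\leq j\leq n$, satisfies (1) and (2). These properties pass to subgroups of finite index, because $\SO(V_j)$ is connected as an algebraic group. By Lemma~\ref{lem-lift}, the surface $X_P$ has an automorphism of positive entropy, and the Zariski closure of $\Aut(X_P)^*$ contains every $\SO(V_j)$. We conclude by Lemma~\ref{lem-n}.
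\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-main}]
Property (2) implies that $\Aut(X)^*$ is not virtually solvable. By the Tits alternative \cite{Tits} it contains a nonabelian free group, and a free group lifts to $\Aut(X)$.

The condition $|-2K|=\emptyset$ is open, and it holds somewhere in every characteristic. To see this, choose nine points on a smooth cubic $B$ such that $2\chi(K)\neq0$. The only sextic singular at these points is $2B$, so it suffices to take the tenth point outside $B$. We may therefore assume that $X$ satisfies (2) and that $|-2K|=\emptyset$.

The Main Theorem of \cite{CD} states that if $n\geq10$ and the automorphisms over the algebraic closure give a subgroup of finite index in $W_n$, then either $X$ is a Coble surface or the points lie on a cuspidal cubic. In both cases $|-2K|\neq\emptyset$. By Lemma~\ref{lem-finite}, our surface is not unnodal. Let $R$ be a smooth rational curve with $R^2\leq-2$.

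The class of $R$ is not a multiple of the primitive class $K$. Indeed, if $R=-aK$ with $a>0$, then adjunction gives $a(a-1)K^2=-2$, so $a=2$. Hence the projection of $R$ to $\Lambda_n\otimes\RR$ is nonzero. By (2) this projection has an infinite orbit under $\Aut(X)^*$, and so $R$ has infinitely many translates.
\end{proof}

\section{Computations}\label{sec-5}

We identify the Lie algebra of an orthogonal group with the second exterior power of the underlying space, where $(a\wedge b)(x)=(b\cdot x)a-(a\cdot x)b$. The bracket is
\begin{equation}\label{eq-bracket}
[a\wedge b,c\wedge d]=(b\cdot c)\,a\wedge d-(a\cdot c)\,b\wedge d-(b\cdot d)\,a\wedge c+(a\cdot d)\,b\wedge c.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem-ten}]
The lattice $\Lambda_{10}$ has signature $(1,9)$, so $s=f\cdot f'$ is nonzero. Changing the sign of $f'$ if necessary, we assume that $s>0$. The orthogonal complement $M$ of $f$ and $f'$ in $\Lambda_{10}$ is negative definite of rank $8$. For all $a$ in a sublattice of finite index in $M$, both $t_{f,a}$ and $t_{f',a}$ lie in $\Gamma$.

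Choose such an $a\neq0$ and write $a^2=-2m$ with $m>0$. Both maps preserve the span of $f,a,f'$. In this basis their matrices are
\[ t_{f,a}=\begin{pmatrix}1&2m&ms\\0&1&s\\0&0&1\end{pmatrix},\qquad
   t_{f',a}=\begin{pmatrix}1&0&0\\s&1&0\\ms&2m&1\end{pmatrix}.\]
Their product has trace $3+4ms+m^2s^2>3$. It therefore has an eigenvalue of absolute value greater than $1$.

We have $t_{f,a}=\exp(a\wedge f)$, and a lattice is Zariski dense in the vector space that it spans. Hence the Lie algebra of the Zariski closure of $\Gamma$ contains $f\wedge a$ and $f'\wedge b$ for all $a,b\in M\otimes\RR$. By (\ref{eq-bracket}),
\[ [f\wedge a,f'\wedge b]=-s\,a\wedge b-(a\cdot b)\,f\wedge f'.\]
Taking $a=b$ gives $f\wedge f'$, and then we get every $a\wedge b$. These elements span $\bigwedge^2(\Lambda_{10}\otimes\RR)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-n}]
The subspaces $V_j$ span $\Lambda_n\otimes\RR$, and each of them contains $u=E_1-E_2$. For $a\in V_i$ and $b\in V_j$, the Lie algebra of the subgroup contains $a\wedge u$ and $u\wedge b$. By (\ref{eq-bracket}),
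\[ [a\wedge u,u\wedge b]=-2\,a\wedge b-(a\cdot u)\,u\wedge b-(u\cdot b)\,a\wedge u.\]
Thus it contains $a\wedge b$, and hence all of $\bigwedge^2(\Lambda_n\otimes\RR)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} E. Bedford and K. Kim, \emph{Dynamics of rational surface automorphisms: linear fractional recurrences}, J. Geom. Anal. 19 (2009), 553--583.

\bibitem{CD} S. Cantat and I. Dolgachev, \emph{Rational surfaces with a large group of automorphisms}, J. Amer. Math. Soc. 25 (2012), 863--905.

\bibitem{CLTU} A.-M. Castravet, A. Laface, J. Tevelev and L. Ugaglia, \emph{Blown-up toric surfaces with non-polyhedral effective cone}, J. Reine Angew. Math. 800 (2023), 1--44.

\bibitem{Coble} A. B. Coble, \emph{The ten nodes of the rational sextic and of the Cayley symmetroid}, Amer. J. Math. 41 (1919), 243--265.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

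\bibitem{DO} I. Dolgachev and D. Ortland, \emph{Point sets in projective spaces and theta functions}, Ast\'erisque 165 (1988).

\bibitem{Fakhruddin} N. Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003), 109--122.

\bibitem{Harbourne} B. Harbourne, \emph{Rational surfaces with infinite automorphism group and no antipluricanonical curve}, Proc. Amer. Math. Soc. 99 (1987), 409--414.

\bibitem{Hirschowitz} A. Hirschowitz, \emph{Sym\'etries des surfaces rationnelles g\'en\'eriques}, Math. Ann. 281 (1988), 255--261.

\bibitem{Hrushovski} E. Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem{Igusa3} J. Igusa, \emph{Fibre systems of Jacobian varieties. III}, Amer. J. Math. 81 (1959), 453--476.

\bibitem{IgusaK} J. Igusa, \emph{Kroneckerian model of fields of elliptic modular functions}, Amer. J. Math. 81 (1959), 561--577.

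\bibitem{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc. Colloq. Publ. 45, 1999.

\bibitem{Koitabashi} M. Koitabashi, \emph{Automorphism groups of generic rational surfaces}, J. Algebra 116 (1988), 130--142.

\bibitem{LT} S. Lang and H. Trotter, \emph{Primitive points on elliptic curves}, Bull. Amer. Math. Soc. 83 (1977), 289--292.

\bibitem{McMullen} C. McMullen, \emph{Dynamics on blowups of the projective plane}, Publ. Math. IH\'ES 105 (2007), 49--89.

\bibitem{Nagata} M. Nagata, \emph{On rational surfaces. II}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 33 (1960), 271--293.

\bibitem{Oguiso} K. Oguiso, \emph{A surface in odd characteristic with discrete and non-finitely generated automorphism group}, Adv. Math. 375 (2020), 107397.

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\bibitem{Totaro} B. Totaro, \emph{Hilbert's 14th problem over finite fields and a conjecture on the cone of curves}, Compos. Math. 144 (2008), 1176--1198.

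\bibitem{Uehara} T. Uehara, \emph{Rational surface automorphisms with positive entropy}, Ann. Inst. Fourier 66 (2016), 377--432.

\end{thebibliography}

\end{document}
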